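\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\title{Closed $G_2$ Geometry And \\ Hyperbolic Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the topology of compact $7$-manifolds carrying a closed $G_2$-structure. We prove that there are simply connected examples with arbitrarily large second and third Betti numbers, hence infinitely many homotopy types. They are obtained from semi-flat coassociative fibrations whose monodromy is a hyperbolic reflection group. The same construction gives examples with $b^1=0$ that admit no torsion-free $G_2$-structure.

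Using twistor spaces we show that for every finitely presented group $\Gamma$ there is a compact manifold with a closed $G_2$-structure and fundamental group $\Gamma\times\Z$. From minimal surfaces in a quadric we also construct compact extremally Ricci-pinched $G_2$-structures that are not locally homogeneous.
\end{abstract}

\section{Introduction}

A $G_2$-structure on a $7$-manifold is given by a $3$-form $\phi$, and is torsion-free when both $\phi$ and $*\phi$ are closed. If we only ask that $d\phi=0$ we have a {\em closed $G_2$-structure}. These stand to holonomy $G_2$ much as symplectic structures stand to K\"ahler geometry, and the constructions of compact manifolds of holonomy $G_2$ \cite{joyce}, \cite{kov}, \cite{chnp}, \cite{jk} all begin by producing one. A basic problem of the subject \cite{bryant}, \cite{don} is to determine which compact manifolds admit a closed $G_2$-structure.

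Examples are scarce. There are locally homogeneous ones \cite{fer}, \cite{confer}, \cite{kathlauret}, and by resolving finite quotients of nilmanifolds one finds examples with $b^1=1$ and no torsion-free structure \cite{ffkm}, \cite{mm}. To our knowledge the simply connected examples in the literature all come from constructions of holonomy $G_2$ metrics and are finite in number.

Our main result is Theorem \ref{main}, which states that {\em there are compact simply connected $7$-manifolds with closed $G_2$-structures and arbitrarily large $b^2$ and $b^3$}. In Theorem \ref{groups} we show that {\em $\Gamma\times\Z$ is the fundamental group of a compact manifold with a closed $G_2$-structure, for every finitely presented group $\Gamma$}. It is not known whether manifolds of holonomy $G_2$ have bounded Betti numbers. Our result shows that no such bound can follow from the condition $d\phi=0$ alone. We do not decide whether our simply connected examples admit metrics of holonomy $G_2$.\\

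The starting point is the semi-flat construction in Baraglia's thesis \cite{bar}. A positive definite immersed $3$-manifold in $\wedge^2\R^4\simeq\R^{3,3}$ determines a closed $G_2$-structure fibred by coassociative tori, which is torsion-free when the immersion is minimal. The same thesis studies equivariant minimal surfaces in quadrics. Once we give up minimality in $\R^{3,3}$, such surfaces provide semi-flat structures over compact bases of large topology. The difficulty is then to kill the fundamental group.

In Section \ref{prelim} we collect the gluing results we need. The main one is an equivariant form of a resolution theorem of Mart\'in-Merch\'an \cite{mm}, which builds on work of Joyce and Karigiannis \cite{jk}. We include a proof.

In Section \ref{semiflat} we recall the semi-flat construction and give a first application. Bryant \cite{bryant} introduced the extremally Ricci-pinched closed $G_2$-structures, and Ball \cite{ball} related a class of these to minimal submanifolds of a quadric and found complete inhomogeneous examples. The compact examples of which we are aware are locally homogeneous. Theorem \ref{erp} gives compact examples that are not.

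Section \ref{simply} contains the proof of the main theorem. We divide a semi-flat structure over $\HH^2\times S^1$ by the reflection group of a right-angled polygon. The resulting orbifold is singular along the $2$-torsion sections. We smooth these singularities using a holomorphic quadratic differential, chosen so that every reflection acquires a fixed $S^1\times S^2$, and then resolve these fixed sets. A change of signs gives examples with $b^1=0$ and no torsion-free structure.

In Section \ref{twistor} we treat arbitrary groups. Here we follow the strategy used by Fine and Panov \cite{finepanov} for symplectic $6$-manifolds with $c_1=0$. Section \ref{further} lists some problems that remain.

\section{Closed $G_2$-structures and resolutions}\label{prelim}

In Section \ref{positive} we give two ways of producing closed positive forms. In Section \ref{resolve} we combine them to resolve the simplest quotient singularities.

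\subsection{Positive forms}\label{positive}

A $3$-form on a $7$-dimensional vector space is {\em positive} if in some basis it equals
\begin{equation}\label{standard}
e^{123}+e^1\wedge\omega_1+e^2\wedge\omega_2+e^3\wedge\omega_3,
\end{equation}
where $\omega_1=e^{45}+e^{67}$, $\omega_2=e^{46}-e^{57}$ and $\omega_3=-e^{47}-e^{56}$. This is an open condition. A closed $G_2$-structure is a closed $3$-form that is positive at each point. Putting $dz_1=e^4+ie^5$ and $dz_2=e^6+ie^7$ we have $\omega_2-i\omega_3=dz_1\wedge dz_2$. It follows that if $\Omega$ is a non-zero $(3,0)$-form and $\omega$ any positive $(1,1)$-form on $\C^3$, then
\begin{equation}\label{cyl}
dt\wedge\omega+{\rm Re}\,\Omega
\end{equation}
is positive on $\R\times\C^3$. No normalisation is required since we may rescale $t$.

\begin{defn}
Let $P\to B$ be a bundle of $4$-manifolds over a $3$-manifold and let $\eta$ be a $3$-form on $P$ vanishing on the fibres. Contracting $\eta$ with a lift of $v\in T_bB$ gives a well defined $2$-form $\eta_v$ on the fibre. We call $\eta$ {\em definite} if $\eta_v\wedge\eta_v$ is nowhere zero for all $v\neq0$.
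\end{defn}

If $\eta$ is definite then the $\eta_v$ are the self-dual forms of a conformal structure, so at each point the map $v\mapsto\eta_v$ can be written as $\sum e^i\otimes\omega_i$. The form $\sum e^i\wedge\omega_i+Ce^{123}$ is positive exactly when $C>0$. Thus $\eta$ determines an orientation of $B$, provided the fibres are connected. The following is Thurston's argument \cite{thurston}, as adapted to $G_2$ geometry by Donaldson \cite{don}.

\begin{lem}\label{large}
Let $\eta$ be definite and let $dvol_B$ be a volume form giving this orientation. On any compact subset of $P$ the form $\eta+C\,dvol_B$ is positive for all large $C$.
\end{lem}
\begin{proof}
Choose a horizontal distribution and write $\eta=\eta_{1,2}+\eta_{2,1}+\eta_{3,0}$, where the first index is the horizontal degree. Multiply a horizontal coframe by $C^{1/3}$ and a vertical coframe by $C^{-1/6}$. In the new coframe $\eta_{1,2}+C\,dvol_B$ is a positive form whose coefficients do not depend on $C$, and the remaining terms are $O(C^{-1/2})$.
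\end{proof}

\begin{lem}\label{interp}
Let a compact group act on $M$ preserving a closed $G_2$-structure $\phi$ and a compact submanifold $L$. Let $\phi'$ be an invariant closed $3$-form near $L$ which equals $\phi$ at each point of $L$. Then there is an invariant closed $G_2$-structure on $M$ equal to $\phi'$ near $L$ and to $\phi$ outside any given neighbourhood of $L$.
\end{lem}
\begin{proof}
Let $r$ be the distance to $L$. Then $\phi'-\phi=O(r)$, and radial integration in an invariant tubular neighbourhood gives an invariant primitive $\beta=O(r^2)$. Let $\chi$ be a compactly supported function equal to $1$ near $0$. The form $\phi+d(\chi(r/\delta)\beta)$ differs from $\phi$ by $O(\delta)$, so it is positive for small $\delta$.
\end{proof}

\subsection{Resolution of quotients}\label{resolve}

Let $(M,\phi)$ be a compact manifold with a closed $G_2$-structure and let $K$ be a compact Lie group of automorphisms. Let $F\subset K$ be a finite normal subgroup whose stabilisers all have order at most $2$, and let $L$ be the set of points with non-trivial stabiliser in $F$. Every involution in $G_2$ is conjugate to ${\rm diag}(1,1,1,-1,-1,-1,-1)$. Hence $L$ is a compact associative submanifold and $M/F$ has transverse singularities $\R^4/\pm1$ along the $3$-manifold $L/F$.

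\begin{prop}\label{res}
Suppose $L$ carries a $K$-invariant closed $1$-form $\alpha$ without zeros. Then there is a $K$-equivariant resolution $X\to M/F$, replacing each point of $L/F$ by a $2$-sphere, such that $X$ has a $K$-invariant closed $G_2$-structure. Moreover
\begin{equation}\label{betti}
b^k(X)=b^k(M/F)+b^{k-2}(L/F),
\end{equation}
and $\pi_1(X/F')\simeq\pi_1(M/F')$ for every finite group $F'$ with $F\subset F'\subset K$. In particular $\pi_1(X)\simeq\pi_1(M/F)$.
\end{prop}
\begin{proof}
Let $\nu$ be the normal bundle of $L$. Along $L$ we can write $\phi$ in the form (\ref{standard}) with $e^{123}=dvol_L$ and $e^1=\alpha/|\alpha|$. Then $\omega_1$ is the K\"ahler form of a Hermitian structure on $\nu$. Let $P\to L$ be obtained by blowing up the origin in each fibre of $\nu/\pm1$. We fix a $K$-invariant unitary connection on $\nu$ and use it to extend forms on the fibres to forms on $\nu$ and $P$.

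On each fibre of $\nu$ let $\lambda_i=\frac12\iota_E\omega_i$, where $E$ is the Euler field. Put
\[
\eta_0=-d\left(e^1\wedge\lambda_1+e^2\wedge\lambda_2+e^3\wedge\lambda_3\right).
\]
This form is globally defined and homogeneous of degree $2$ under dilations. The closed form $dvol_L+\eta_0$ equals $\phi$ along $L$. By Lemma \ref{interp} we may assume that it equals $\phi$ on a tubular neighbourhood $\{r<\delta\}$.

In the chart $x=z_1^2$, $y=z_2/z_1$ on a fibre of $P$ we have $\lambda_2-i\lambda_3=\frac12x\,dy$. So $\lambda_2,\lambda_3$ extend smoothly to $P$, and $\omega_2-i\omega_3$ extends to a holomorphic symplectic form on each fibre. It remains to modify $\lambda_1=\frac12r^2\theta$, where $\theta$ is the connection form of the circle bundle $S(\nu)\to\mathbb{P}(\nu)$. For $R$ large we can choose a $K$-invariant function $h$ on $L\times[0,\infty)$ such that $\partial h/\partial r>0$ for $r>0$ and
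\[
h=|\alpha|+r^4\ \text{ near } r=0,\qquad h=\tfrac12r^2\ \text{ for } r\ge R.
\]
Define
\[
\eta=-d\left(h\,e^1\wedge\theta+e^2\wedge\lambda_2+e^3\wedge\lambda_3\right).
\]
Since $r^2$ is the norm in the line bundle $P\to\mathbb{P}(\nu)$, the form $r^4\theta$ is smooth on $P$. The only singular term inside the bracket is therefore $\alpha\wedge\theta$. As $\alpha$ is closed, its derivative is $-\alpha\wedge d\theta$, which is pulled back from $\mathbb{P}(\nu)$. Hence $\eta$ is a smooth closed form on $P$.

The form $\eta$ vanishes on the fibres and induces on them the triple $d(h\theta)$, $\omega_2$, $\omega_3$. By the choice of $h$ the first of these is a K\"ahler form, so $\eta$ is definite. It determines the orientation $dvol_L$, because $\eta=\eta_0$ for $r\ge R$. By Lemma \ref{large} the form $dvol_L+\epsilon^2\eta$ is positive on $\{r\le2R\}$ for small $\epsilon$. For $r\ge R$ it is the pull-back of $dvol_L+\eta_0$ under dilation by $\epsilon$. Taking $2\epsilon R<\delta$, we use this dilation to glue $\{r\le2R\}/F\subset P/F$ into $M/F$. This gives $X$ and its closed $G_2$-structure.

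The exceptional set is an $S^2$-bundle over $L/F$ whose normal bundle has degree $-2$ on the spheres. So there is a global real cohomology class which is non-zero on the spheres, and (\ref{betti}) follows from the Leray spectral sequence. Finally $K$ preserves the complex structure on $\nu$, so each fibre of $X/F'\to M/F'$ is a point or the quotient of $S^2$ by a finite group of rotations. A surjective map of compact polyhedra whose fibres are simply connected polyhedra induces an isomorphism of fundamental groups \cite{smale}.
\end{proof}

\section{Semi-flat closed $G_2$-structures}\label{semiflat}

We recall the semi-flat construction and show how surface group representations give compact examples. The application in Section \ref{minimal} is independent of the later sections.

\subsection{The semi-flat construction}\label{construction}

Let $V$ be a real $4$-dimensional vector space with a lattice $\Lambda$ and a volume form $dx$. Give $\wedge^2V^*$ the inner product of signature $(3,3)$ defined by $a\wedge b=2\langle a,b\rangle dx$. Let $B$ be a $3$-manifold and suppose $\pi_1(B)$ acts linearly on $V$ preserving $\Lambda$ and $dx$. Let $u:\tilde B\to\wedge^2V^*$ be an equivariant immersion of the universal cover with positive definite induced metric. We regard $u$ as a $2$-form on the associated bundle $X\to B$ with fibre $V/\Lambda$. Then $du$ is definite and we orient $B$ accordingly. By \cite[Section 6.2.3]{bar} the form
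\begin{equation}\label{sf}
\phi=dvol_B+du
\end{equation}
is a closed $G_2$-structure, the fibres have volume form $dx$, and
\begin{equation}\label{dpsi}
d*\phi=dvol_B\wedge\Delta u.
\end{equation}
Here $\Delta$ is the trace of the Hessian for the induced metric.

\subsection{Relation to minimal surfaces}\label{minimal}

The torsion of a closed $G_2$-structure is the $2$-form $\tau$ with $d*\phi=\tau\wedge\phi$. Bryant \cite{bryant} proved that on a compact manifold $\int|{\rm Ric}^0|^2\ge\frac{4}{21}\int{\rm Scal}^2$, with equality if and only if
\begin{equation}\label{erpeq}
d\tau=\tfrac16|\tau|^2\phi+\tfrac16*(\tau\wedge\tau).
\end{equation}
A solution with $\tau\ne0$ is called {\em extremally Ricci-pinched}. The following observation is contained in the work of Ball \cite{ball}.

\begin{lem}\label{quadric}
If $\langle u,u\rangle=-1$ and $\Delta u=3u$ then (\ref{sf}) is extremally Ricci-pinched.
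\end{lem}
\begin{proof}
Since $u$ is orthogonal to its derivatives, it is anti-self-dual on the fibres and $u\wedge du=0$. From (\ref{dpsi}) we get $\tau=3u$. Thus $|\tau|^2=18$ and $*(\tau\wedge\tau)=-18\,dvol_B$. Both sides of (\ref{erpeq}) equal $3du$.
\end{proof}

We need a solution whose monodromy preserves a lattice. Let $A$ be an indefinite quaternion division algebra over $\Q$. A torsion-free subgroup of finite index in the norm one units of an order of $A$ is the fundamental group $\Pi$ of a compact hyperbolic surface $\Sigma$. Let $\gamma\in\Pi$ represent a non-separating simple closed geodesic. Choose a real quadratic field $k\not\simeq\Q(\gamma)$ which splits $A$. Then $\Pi\subset{\rm SL}(2,k)$ preserves an $\mathcal{O}_k$-lattice $\Lambda\subset k^2$. We have $V=\Lambda\otimes\R=\R^2\oplus\R^2$, and $\Pi$ acts on the two summands by conjugate Fuchsian representations.

The field $k(\gamma)$ is totally real of degree $4$. By Dirichlet's theorem its elements of determinant $1$ which preserve $\Lambda$ form a group of rank $2$. Their signed translation lengths along the axes of $\gamma$ in the two summands form a lattice in $\R^2$. We may therefore choose such an element $g$ with positive eigenvalues whose two translation lengths differ. Write $\Pi$ as an HNN extension over $\langle\gamma\rangle$ and multiply the stable letter by $g$. This gives a new action of $\Pi$ on $\Lambda$. On the two summands it is obtained by Fenchel--Nielsen twists of different lengths, so it consists of two Fuchsian representations defining distinct points of Teichm\"uller space.

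Now decompose $\wedge^2V^*=\R^{2,2}\oplus\R^{1,1}$, where $\R^{2,2}$ is dual to the tensor product of the summands. For a suitable sign of $dx$ there is an equivariant positive definite minimal immersion $v$ of $\tilde\Sigma$ in the quadric $\langle v,v\rangle=-1$ of $\R^{2,2}$ \cite{mess}, \cite{bbz}. It satisfies $\Delta v=2v$. Its curvature is $-1+|q|^2$ for a holomorphic quadratic differential $q$, and $q\not\equiv0$ since the two points of Teichm\"uller space are distinct. As $q$ has zeros, the curvature is not constant.

A totally positive unit of infinite order in $\mathcal{O}_k$ preserves $\Lambda$ and commutes with $\Pi$. It acts trivially on $\R^{2,2}$ and by a boost on $\R^{1,1}$. Let $y(t)$ parameterise a branch of the hyperbola $\langle y,y\rangle=-1$ in $\R^{1,1}$ by arc length. Then
\[
u=\sqrt{2/3}\,v+\sqrt{1/3}\,y:\tilde\Sigma\times\R\to\wedge^2V^*
\]
is equivariant for $\Pi\times\Z$ and satisfies the hypotheses of Lemma \ref{quadric}. We obtain an extremally Ricci-pinched structure on a $T^4$-bundle over $\Sigma\times S^1$. The kernel of $\tau\wedge\tau$ is the horizontal distribution, whose leaves are locally isometric to the base. Their scalar curvature is a local invariant of $\phi$ and is not constant. This proves the following.

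\begin{thm}\label{erp}
There are compact $7$-manifolds with extremally Ricci-pinched closed $G_2$-structures that are not locally homogeneous.
\end{thm}

\section{Simply connected examples}\label{simply}

In Section \ref{polygons} we construct a semi-flat structure invariant under a reflection group. In Section \ref{model} we describe it near the $2$-torsion sections and in Section \ref{smoothing} we smooth the quotient by $-1$. The remaining singularities are resolved in Section \ref{topology}, where we determine the fundamental group.

\subsection{Right-angled polygons}\label{polygons}

Let $V=\C^2$ with coordinates $v_1,v_2$. Put $\zeta=e^{i\pi/3}$, $\Lambda=\Z[\zeta]^2$ and $T^4=V/\Lambda$. Consider the real $2$-forms
\[
u_0=\tfrac i2(dv_1\wedge d\overline v_1+2\,dv_2\wedge d\overline v_2),\qquad
\kappa=\tfrac i2(dv_1\wedge d\overline v_1-2\,dv_2\wedge d\overline v_2).
\]
The orbit of $u_0$ under ${\rm SL}(2,\C)$ is the hyperboloid model of $\HH^3$, and the equation $u\wedge\kappa=0$ cuts out a hyperbolic plane $\HH^2$ through $u_0$. Let $D\subset{\rm SL}(2,\C)$ be the subgroup preserving $\kappa$ up to sign. Then $D/\pm1$ is the full isometry group of $\HH^2$. An element reverses the orientation of $\HH^2$ exactly when it changes the sign of $\kappa$.

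\begin{lem}
The matrices
\[
\sigma_j=\left[\begin{matrix}1&2\zeta^j\\-\zeta^{-j}&-1\end{matrix}\right],\qquad j\in\Z/6,
\]
lie in $D$, preserve $\Lambda$ and act on $\HH^2$ as the reflections in the sides of a regular right-angled hexagon.
\end{lem}
\begin{proof}
We have $\det\sigma_j=1$, $\sigma_j^2=-1$ and
\[
|v_1+2\zeta^jv_2|^2-2|\zeta^{-j}v_1+v_2|^2=-|v_1|^2+2|v_2|^2.
\]
So $\sigma_j$ reverses $\kappa$ and acts on $\HH^2$ as a reflection. The trace of $\sigma_j\sigma_{j+m}$ is $2-4\cos(m\pi/3)$, which equals $0,4,6$ for $m=1,2,3$. Thus consecutive mirrors are perpendicular and the others are disjoint. The mirrors are permuted cyclically by ${\rm diag}(\zeta,1)$, which acts as a rotation through $\pi/3$ about $u_0$. The result follows.
\end{proof}

Fix $m\ge1$ and put $n=2m+4$. A row of $m$ hexagons of the resulting tiling, joined along opposite sides, is a right-angled polygon with $n$ sides. Let $W$ be the group generated by the reflections $r_1,\dots,r_n$ in its sides and let $\tilde W$ be its preimage in $D$. Then $\tilde W$ preserves $\Lambda$. Every lift to $\tilde W$ of a reflection has square $-1$.

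The defining relations of $W$ are $r_j^2=(r_jr_{j+1})^2=1$, with indices taken modulo $n$. Since $n$ is even we can let $W$ act on $S^1=\R/\Z$ by
\begin{equation}\label{circle}
r_j(t)=-t\ \text{ for $j$ even},\qquad r_j(t)=\tfrac12-t\ \text{ for $j$ odd}.
\end{equation}
The half-turn about a vertex acts as $t\mapsto t+\frac12$. Therefore each non-trivial stabiliser for the action of $W$ on $\HH^2\times S^1$ has order $2$ and is generated by a reflection. The quotient $B=(\HH^2\times S^1)/W$ is a compact $3$-orbifold whose singular set is a link.

Let $u$ be the tautological $2$-form on $\HH^2\times T^4$ and let $\mu$ be the area form of $\HH^2$, for an orientation to be fixed in a moment. On $\HH^2\times T^4\times S^1$ we define
\begin{equation}\label{phi}
\phi=dt\wedge(\mu+\kappa)+du.
\end{equation}
Up to a constant in the volume term, this is the semi-flat form of the immersion $(u,t)\mapsto u+t\kappa$. It is closed. It is also invariant under $\tilde W$, since a reflection changes the signs of $dt$, $\mu$ and $\kappa$.

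To check positivity put $z_1=v_1$ and $z_2=\sqrt2\,\overline v_2$. Then $\kappa=\frac i2\sum dz_j\wedge d\overline z_j$, and the tangent vectors to $\HH^2$ at $u_0$ are the forms ${\rm Re}(w\,dz_1\wedge dz_2)$ with $w\in\C$. We give $\HH^2$ the orientation, and hence the complex structure, for which $w$ is complex linear. At points over $u_0$ we then have
\begin{equation}\label{atpoint}
\phi=dt\wedge(\mu+\kappa)+{\rm Re}(dw\wedge dz_1\wedge dz_2).
\end{equation}
This has the form (\ref{cyl}). By homogeneity $\phi$ is positive everywhere.

Let $\Pi\subset\tilde W$ consist of the elements that are congruent to $1$ modulo $6$ and act trivially on $S^1$. It is a torsion-free normal subgroup of finite index, which we identify with its image in $W$. Set
\[
\Sigma=\HH^2/\Pi,\qquad Y=(\HH^2\times T^4)/\Pi,\qquad F=W/\Pi.
\]
Then $\Sigma$ is a compact Riemann surface and $\phi$ descends to $Y\times S^1$. The fixed set of $-1$ on $Y$ consists of sixteen sections $\Sigma_p$, one for each $2$-torsion point $p\in T^4$. The finite group $F$ acts on $Y/\pm1$.

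\subsection{The local model}\label{model}

Translation by $p$ identifies a neighbourhood of $\Sigma_p$ with a neighbourhood of the zero section in $(\HH^2\times V)/\Pi$. We now give the quotient of this bundle by $\pm1$ an integrable complex structure.

Let $K_\Sigma$ be the canonical bundle. We identify it with the real cotangent bundle by taking real parts, so that all isometries act on it. In a local coordinate $w$ a point of $K_\Sigma^{\oplus3}$ is written $a\,dw$ with $a=(a_1,a_2,a_3)\in\C^3$. The reflection $w\mapsto\overline w$ acts by $a\mapsto\overline a$. For a holomorphic quadratic differential $q=q(w)dw^2$ define
\begin{equation}\label{Nq}
N_q=\{a_1^2+a_2^2+a_3^2=q(w)\}\subset K_\Sigma^{\oplus3},\qquad
\Omega_q=-\frac{dw\wedge da_1\wedge da_2}{4a_3}.
\end{equation}
These are the local Calabi--Yau threefolds of \cite{dddhp}. Neither $N_q$ nor $\Omega_q$ depends on the coordinate. If $q$ has simple zeros then $N_q$ is smooth and the projection to $\Sigma$ has non-degenerate critical points. In this case $\Omega_q$, being a Poincar\'e residue, is a holomorphic volume form. We call $q$ {\em invariant} if $F$ preserves $N_q$. Then the orientation reversing elements take $\Omega_q$ to its conjugate and the others preserve it, so ${\rm Re}\,\Omega_q$ is $F$-invariant.

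The stabiliser of $u_0$ in $D$ acts on $T_{u_0}\HH^2\times V$ by the group generated by
\[
(w,z)\mapsto(e^{-2i\theta}w,e^{i\theta}z),\qquad (w,z_1,z_2)\mapsto(\overline w,\overline z_2,-\overline z_1).
\]
The map
\begin{equation}\label{veronese}
(z_1,z_2)\mapsto\left(z_1^2+z_2^2,\ i(z_1^2-z_2^2),\ 2iz_1z_2\right)dw
\end{equation}
is equivariant for these transformations, so it extends to a $D$-equivariant map on $\HH^2\times V$. This identifies the quotient of $(\HH^2\times V)/\Pi$ by $\pm1$ with $N_0$. Under (\ref{veronese}) we have
\[
\Omega_0=dw\wedge dz_1\wedge dz_2,\qquad \textstyle\sum|a_j|^2=2(|z_1|^2+|z_2|^2)^2.
\]

Let $\|a\|$ be the norm on $K_\Sigma^{\oplus3}$ given by the hyperbolic metric. Choose $c>0$ so that $c\|a\|=\frac12(|z_1|^2+|z_2|^2)$ on the fibre over $u_0$. For $\epsilon\ge0$ define
\[
\omega_\epsilon=\mu+ic\,\partial\overline\partial\sqrt{\|a\|^2+\epsilon}.
\]
The form
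\[
\Phi_0=dt\wedge\omega_0+{\rm Re}\,\Omega_0
\]
lifts to a smooth closed invariant form on $((\HH^2\times V)/\Pi)\times S^1$. By (\ref{atpoint}) and homogeneity it equals $\phi$ at each point of the zero section.

\begin{lem}\label{kahler}
There is a $\delta_0>0$ such that $\omega_\epsilon$ is a K\"ahler form on $\{\|a\|\le\delta_0\}\subset K_\Sigma^{\oplus3}$ for every $\epsilon>0$.
\end{lem}
\begin{proof}
Near any point of $\Sigma$ there is a holomorphic coordinate and a holomorphic frame in which $\|a\|^2=(1-|w|^2)^2\sum|a_j|^2$. At $w=0$ the complex Hessian of $\sqrt{\|a\|^2+\epsilon}$ has no mixed terms. It is positive definite in the $a$ directions. In the $w$ direction it equals $-\|a\|^2/\sqrt{\|a\|^2+\epsilon}\ge-\|a\|$, and this is dominated by $\mu$ when $\|a\|$ is small.
\end{proof}

\subsection{Smoothing by quadratic differentials}\label{smoothing}

By a {\em mirror} we mean the fixed geodesic of a reflection in $W$. An invariant quadratic differential is real on vectors tangent to a mirror. If it has no zeros on the mirror then it has a well defined sign there.

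\begin{lem}\label{qd}
There is an invariant holomorphic quadratic differential $q$ with simple zeros, none of them on a mirror, which is positive on the mirror of $r_j$ for $j$ even and negative for $j$ odd.
\end{lem}
\begin{proof}
Let $\xi$ map the polygon conformally onto the upper half-plane, sending the vertices to finite points $x_1,\dots,x_n$. By reflection $\xi$ extends to a meromorphic function on $\HH^2$ with $\xi\circ r_j=\overline\xi$. It has local degree $2$ at the vertices of the tiling and is unramified elsewhere. Take distinct points $c_1,\dots,c_m$ in the upper half-plane and put
\[
q=\pm\frac{\prod_{l=1}^m(\xi-c_l)(\xi-\overline c_l)}{\prod_{j=1}^n(\xi-x_j)}\,d\xi^2.
\]
Since $n=2m+4$ this is regular and non-zero where $\xi=\infty$. It is also regular and non-zero at the vertices, where $\xi-x_j$ is the square of a local coordinate. Its sign changes at each $x_j$, and we choose the overall sign as required.
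\end{proof}

Let $s$ be a $\tilde W$-invariant function from the $2$-torsion points of $T^4$ to $\{\pm1\}$.

\begin{prop}\label{smooth}
For small $\epsilon>0$ there is a compact $6$-manifold $Y_s$ with an action of $F$, obtained from $Y/\pm1$ by replacing a neighbourhood of each $\Sigma_p$ with a compact piece of $N_{s(p)\epsilon q}$, such that $Y_s\times S^1$ has an $F$-invariant closed $G_2$-structure. The projection to $\Sigma$ extends to an equivariant Lefschetz fibration $Y_s\to\Sigma$ whose smooth fibre is the Kummer surface.
\end{prop}
\begin{proof}
By Lemma \ref{interp}, applied to the group $\tilde W/\Pi$, we may assume that $\phi=\Phi_0$ on the neighbourhood $\{\|a\|\le\delta\}$ of each $\Sigma_p\times S^1$, where $2\delta<\delta_0$. Fix $p$ and write $q'=s(p)\epsilon q$. By Lemma \ref{kahler} and (\ref{cyl}),
\[
\Phi_\epsilon=dt\wedge\omega_\epsilon+{\rm Re}\,\Omega_{q'}
\]
is an $F$-invariant closed $G_2$-structure on the part of $N_{q'}\times S^1$ where $\|a\|\le\delta_0$.

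Let $U=\{\delta/2\le\|a\|\le\delta\}\subset N_0$ and define $\iota_\epsilon:U\to N_{q'}$ by
\[
\iota_\epsilon(w,a)=\left(w,\ a+\frac{q'(w)\,\overline a}{2\sum|a_j|^2}\right).
\]
This takes values in $N_{q'}$ because $\sum a_j^2=0$ on $N_0$. It is independent of the coordinate, equivariant and fibre preserving. As $\epsilon\to0$ it converges smoothly to the inclusion of $U$. For small $\epsilon$ it is therefore an embedding, and its image is a collar of the boundary of a compact piece of $N_{q'}$. The smooth fibres of this piece are disc bundles in $T^*S^2$. We glue it in by means of $\iota_\epsilon$. Doing this for all $p$ defines $Y_s$ and its projection to $\Sigma$.

The difference $\iota_\epsilon^*\Phi_\epsilon-\Phi_0$ tends smoothly to zero on $U\times S^1$. We claim that it is exact. The forms $\iota_\epsilon^*\omega_\epsilon$ and $\omega_0$ are both cohomologous to $\mu$. The closed $3$-form $\iota_\epsilon^*\Omega_{q'}-\Omega_0$ vanishes on the fibres of $U\to\Sigma$. These fibres are homotopy equivalent to $\mathbb{RP}^3$ and the base is a surface, so restriction to a fibre is injective on $H^3(U,\R)$. This proves the claim.

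By Hodge theory on the compact manifold with boundary $U\times S^1$, we can write $\iota_\epsilon^*\Phi_\epsilon-\Phi_0=d\beta_\epsilon$ with $\beta_\epsilon\to0$ smoothly. By averaging we make $\beta_\epsilon$ invariant under $F$, and we use the same $\beta_\epsilon$ for all $p$ with a given value of $s(p)$. Let $\chi$ be a function of $\|a\|$ equal to $1$ near $\delta/2$ and to $0$ near $\delta$. For small $\epsilon$ the form $\Phi_0+d(\chi\beta_\epsilon)$ is positive, and it joins $\Phi_\epsilon$ to $\phi$.
\end{proof}

\subsection{Topology of the resolution}\label{topology}

Let $\tilde Y_s\to\HH^2$ be the pull-back of $Y_s\to\Sigma$. It is a Lefschetz fibration over a disc with simply connected fibre, so $\tilde Y_s$ is simply connected. The group $W$ acts on it.

\begin{lem}\label{fixed}
Let $r\in W$ be a reflection with mirror $\ell$. The fixed set of $r$ in $\tilde Y_s$ consists of one copy of $\ell\times S^2$ for each $2$-torsion point $p$ fixed by $r$ such that $s(p)q$ is positive on $\ell$.
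\end{lem}
\begin{proof}
All fixed points lie over $\ell$. Let $\sigma\in\tilde W$ lift $r$. If $x\in T^4$ satisfies $\sigma x=\pm x$ then $x=\sigma^2x=-x$. So the fixed points lie in the pieces glued in at the $2$-torsion points $p$ fixed by $r$. Take a coordinate in which $r$ is $w\mapsto\overline w$. The fixed set in such a piece is
\[
\{\,w\in\R,\ a\in\R^3\ :\ a_1^2+a_2^2+a_3^2=s(p)\epsilon q(w)\,\}.
\]
This is a family of $2$-spheres or is empty, according to the sign.
\end{proof}

Consider the action of $F$ on $M=Y_s\times S^1$. The stabilisers have order at most $2$, since this already holds on $\Sigma\times S^1$. Let $L$ be the set of points with non-trivial stabiliser. By Lemma \ref{fixed}, each component of $L/F$ is an $S^2$-bundle over a circle which covers a component of the singular link of $B$. Pulling back a nowhere vanishing $1$-form from the link gives an invariant closed $1$-form on $L$ without zeros. Proposition \ref{res} now provides a resolution $X_s\to M/F$ carrying a closed $G_2$-structure, with $\pi_1(X_s)=\pi_1(M/F)$.

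We have $M/F=(\tilde Y_s\times\R)/\hat W$, where $\hat W$ is the group of pairs consisting of an element of $W$ and a lift to $\R$ of its action on $S^1$. Let $\hat r_j\in\hat W$ be the lift of $r_j$ given by the formulas (\ref{circle}). Then $(\hat r_1\hat r_2)^2$ is the translation $t\mapsto t+1$, so the $\hat r_j$ generate $\hat W$. By Armstrong's theorem \cite{armstrong}, $\pi_1(M/F)$ is the quotient of $\hat W$ by the subgroup generated by the elements that have a fixed point in $\tilde Y_s\times\R$. It remains to choose the signs.

\begin{thm}\label{main}
For every even $n\ge6$ there is a compact simply connected $7$-manifold $X$ with a closed $G_2$-structure such that $b^2(X)\ge n$ and $b^3(X)\ge n$.
\end{thm}
\begin{proof}
Take $s(0)=1$ and $s(p)=-1$ for $p\neq0$. This is invariant because $\tilde W$ acts linearly. If $j$ is even then Lemma \ref{fixed} with $p=0$ shows that $\hat r_j$ has a fixed point. An involution of $(\Z/2)^4$ always fixes a non-zero vector $p$, and this gives a fixed point of $\hat r_j$ when $j$ is odd. Since the $\hat r_j$ generate $\hat W$, the manifold $X=X_s$ is simply connected.

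The $r_j$ have distinct images in the abelianisation of $W$, so no two are conjugate. Their fixed sets therefore give at least $n$ distinct components of $L/F$. Each has $b^0=b^1=1$, and the inequalities follow from (\ref{betti}).
\end{proof}

\begin{thm}\label{bone}
For every $l\ge3$ there is a compact $7$-manifold with a closed $G_2$-structure whose fundamental group is the free product of $l$ copies of $\Z/2$. It has $b^1=0$ and admits no torsion-free $G_2$-structure.
\end{thm}
\begin{proof}
Take $n=2l$ and $s=1$. By Lemma \ref{fixed} the non-trivial elements of $\hat W$ with a fixed point are the lifts of conjugates of the $r_j$ with $j$ even. The subgroup they generate contains the translations. Hence $\pi_1(X_s)$ is obtained from $W$ by setting the even generators equal to $1$, which gives the stated free product. This group is not virtually abelian, so $X_s$ has no Ricci-flat metric \cite{cg}.
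\end{proof}

\section{Twistor spaces and fundamental groups}\label{twistor}

To obtain arbitrary groups we replace the hyperbolic plane by hyperbolic $4$-space. Let $N$ be an oriented hyperbolic $4$-manifold and let $Z\to N$ be its twistor space, the bundle of self-dual $2$-forms of length $\sqrt2$. The symplectic form in the following lemma is due to Reznikov \cite{reznikov}. The lemma amounts to the known fact that $Z$ is symplectic half-flat \cite{podraf}.

\begin{lem}\label{tw}
There is a closed $G_2$-structure on $Z\times S^1$ invariant under the orientation preserving isometries of $N$ and the rotations of $S^1$.
\end{lem}
\begin{proof}
Let $\beta$ be the tautological $2$-form on $Z$. At a given point choose an oriented orthonormal coframe $e^4,\dots,e^7$ of $N$ with $\beta=\omega_1$. The vertical space has basis $\omega_2,\omega_3$. Let $e^2,e^3$ be the dual forms, vanishing on the horizontal space. Since the Levi-Civita connection is torsion-free we have
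\[
d\beta=e^2\wedge\omega_2+e^3\wedge\omega_3.
\]
With this orientation the vertical bundle is the bundle of horizontal $(2,0)$-forms for the complex structure defined by $\beta$. If $N$ has constant curvature $k$, its Euler form is therefore $(e^{23}-k\omega_1)/2\pi$. As $k=-1$ the form $e^{23}+\omega_1$ is closed. Then $dt\wedge(e^{23}+\omega_1)+d\beta$ is closed, and it equals (\ref{standard}) with $e^1=dt$.
\end{proof}

Let $W_{120}$ be the group generated by the reflections in the facets of the compact right-angled $120$-cell in $\HH^4$. We use the following theorem of Panov and Petrunin \cite{panpet}. For every finitely presented group $\Gamma$ there is an orientation preserving subgroup $W'\subset W_{120}$ of finite index such that the topological space $\HH^4/W'$ has fundamental group $\Gamma$.

\begin{thm}\label{groups}
For every finitely presented group $\Gamma$ there is a compact $7$-manifold with a closed $G_2$-structure and fundamental group $\Gamma\times\Z$.
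\end{thm}
\begin{proof}
Take $W'$ as above and let $\Pi=W'\cap[W_{120},W_{120}]$. Finite subgroups of a right-angled Coxeter group inject into its abelianisation, so $\Pi$ is torsion-free. Thus $N=\HH^4/\Pi$ is a compact oriented hyperbolic manifold with an effective action of $F=W'/\Pi\simeq(\Z/2)^l$. The fibres of $Z/F\to N/F$ are quotients of $S^2$ by finite groups of rotations. Hence $\pi_1(Z/F)=\Gamma$, again by \cite{smale}.

Put $M_0=Z\times S^1$ and $F_0=F$. Suppose inductively that $M_i$ is a compact manifold with an effective action of $F_i\times S^1$, where $F_i\simeq(\Z/2)^{l-i}$, such that:
\begin{itemize}
\item the action preserves a closed $G_2$-structure,
\item there is a smooth map $t:M_i\to S^1$ which is $F_i$-invariant and $S^1$-equivariant,
\item $\pi_1(M_i/F_i)=\Gamma\times\Z$.
\end{itemize}
For $i=0$ this holds by Lemma \ref{tw}. If $i<l$ choose an involution $g\in F_i$. Its fixed set is a union of circle orbits, so $dt$ restricts to an invariant closed $1$-form without zeros on it. Apply Proposition \ref{res} to the normal subgroup $\langle g\rangle$ of $F_i\times S^1$. Let $M_{i+1}$ be the resolution of $M_i/\langle g\rangle$ and put $F_{i+1}=F_i/\langle g\rangle$. The map $t$ pulls back to $M_{i+1}$, and the proposition gives the other two properties. The required manifold is $M_l$.
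\end{proof}

\section{Further questions}\label{further}

The following problems are left open.
\begin{enumerate}
\item Do the manifolds of Theorem \ref{main} admit torsion-free $G_2$-structures? If they all do, then holonomy $G_2$ manifolds have unbounded Betti numbers. If not, then there is a simply connected compact manifold with a closed $G_2$-structure and no torsion-free one. We have not found an obstruction that decides between these.
\item Can the factor $\Z$ be removed from Theorem \ref{groups}? In Section \ref{simply} the circle was killed by symmetries reversing $t$. We know of no such symmetry for the structure of Lemma \ref{tw}.
\item The smooth compact fibres of a coassociative fibration carry a definite triple of closed $2$-forms. By the recent preprint \cite{hyper} they are therefore tori or K3 surfaces. Which $3$-manifolds occur as the base of such a fibration for a closed $G_2$-structure, when singular fibres are allowed?
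\end{enumerate}

\end{document}
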